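\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{tikz}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\def\wt{{\mathrm{wt}}}
\def\bF{{\mathbb F}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\fs{{\mathfrak s}}
\def\ft{{\mathfrak t}}
\def\mub{{\overline\mu}}
\def\dl{{\underline d}}
\def\du{{\overline d}}

\title{Tree lattices and Neumann's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A positive definite tree lattice determines a plumbed rational homology sphere, which is the link of a normal surface singularity.
We prove that if such a link bounds a spin rational homology ball, then its Neumann--Siebenmann invariant is zero.
This establishes, for every definite tree, the vanishing that Neumann conjectured in 1980.
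The proof describes the top graded part of Heegaard Floer homology in terms of shortest characteristic covectors.
We also show that a contact structure on the link which bounds a symplectic rational homology ball bounds a Stein structure on a blow-down of the plumbing, and we extend the Mark--Tosun theorem on contact type hypersurfaces in $\bR^4$ from Brieskorn spheres to all homology sphere links.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a tree with a set $V$ of $n$ vertices, each carrying an integer weight $\wt(v)$.
As in \cite{GIM}, the {\em tree lattice} $L=L(T)$ has basis $V$, a vertex $v$ has self-pairing $|v|^2=\wt(v)$, adjacent vertices pair to $-1$, and all other pairs of vertices are orthogonal.
Call $T$ {\em definite} if $L$ is positive definite.
Plumbing disk bundles of Euler number $-\wt(v)$ over spheres gives a 4-manifold $X(T)$ with intersection form $-L$ and oriented boundary $Y(T)$.
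As $T$ ranges over definite trees, $Y(T)$ ranges over the rational homology spheres that are links of normal complex surface germs.

Spin structures $\fs$ on $Y(T)$ correspond to {\em Wu sets}: subsets $W\subset V$ whose sum $w$ satisfies $w\cdot x\equiv |x|^2 \pmod 2$ for all $x\in L$.
The {\em Neumann--Siebenmann invariant} \cite{Neu,Sie} is
\[
\mub(Y(T),\fs)=\frac{|w|^2-n}{8}=\frac18\Big(\sum_{v\in W}\wt(v)-n\Big).
\]
For an integer homology sphere it is an integer lift of the Rokhlin invariant.
Neumann conjectured that it is invariant under homology cobordism, and hence that it vanishes on boundaries of smooth homology balls.
We prove this vanishing for all definite trees.

\begin{thm}\label{thm:main}
Let $T$ be a definite tree.
If $(Y(T),\fs)$ bounds a smooth spin rational homology ball, then $\mub(Y(T),\fs)=0$.
More generally, if $T_1,\dots,T_k$ are definite and the connected sum of the $(Y(T_i),\fs_i)$ bounds such a ball, then $\sum_i\mub(Y(T_i),\fs_i)=0$.
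\end{thm}

\noindent
In particular, a homology sphere singularity link with $\mub\ne0$ has infinite order in the homology cobordism group $\Theta^3_\bZ$.

Behind Theorem~\ref{thm:main} is a structure theorem for Heegaard Floer homology.
We use coefficients in $\bF=\bZ/2$ and place the generator of $HF^-(S^3)=\bF[U]$ in grading $0$.
A covector $\chi\in L^*$ is {\em characteristic} if $\chi\cdot x\equiv|x|^2\pmod 2$ for all $x\in L$.
Characteristic covectors label the spin$^c$ structures on $X(T)$, and their cosets $\fs=\chi+2L$ label those on $Y(T)$.
Each $\chi\in\fs$ determines a class $x_\chi\in HF^-(Y(T),\fs)$, the image of $1\in HF^-(S^3)$ under the map induced by the punctured plumbing.
Let $G(\fs)$ be the graph on the shortest elements of $\fs$ in which two are adjacent if they differ by $2v$ for some $v\in V$.
Set
\[
\delta(\fs)=\max_{\chi\in\fs}\frac{n-|\chi|^2}{4}.
\]

\begin{thm}\label{thm:top}
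Let $T$ be a definite tree, and let $\fs$ be a spin$^c$ structure on $Y=Y(T)$.
\begin{enumerate}
\item The group $HF^-(Y,\fs)$ vanishes in gradings above $\delta(\fs)$.
In grading $\delta(\fs)$ it has a basis consisting of one class $x_\chi$ from each component of $G(\fs)$.
\item If $\fs$ is spin, then the involutive correction terms of $(Y,\fs)$ satisfy
\[
-2\mub\ \le\ \dl\ \le\ d\ =\ \du\ =\ \delta(\fs),
\]
and $\dl=d$ if and only if $d=-2\mub$.
\end{enumerate}
\end{thm}

\noindent
The equality $d=\delta(\fs)$ is not new; see \cite{Kha}.

Neumann and Zagier asked how the obstructions to $[Y(T)]=0\in\Theta^3_\bZ$ compare with one another.
Donaldson's theorem requires $L$ to be isometric to the standard lattice $I_n$ \cite{Don}, and Greene, Issa, and McCoy proved the Neumann--Zagier conjecture that this forces a vertex of weight one \cite{GIM}.
It also forces $\mub\ge0$, but it does not force $\mub=0$.
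By Elkies's theorem \cite{Elk}, a unimodular $L$ has $\delta=0$ exactly when $L\cong I_n$.
Thus Theorem~\ref{thm:top} shows that $\dl$ and $\du$ both vanish exactly when $L\cong I_n$ and the weights in the Wu set add up to $n$.

Saveliev proved the vanishing of $\mub$ for Seifert fibered homology spheres and for some further plumbings, using the orbifold $10/8$ theorem \cite{Sav}.
Stipsicz proved it for rational singularities \cite{Sti}.
Dai \cite{Dai} and Dai--Manolescu \cite{DM} treated almost rational trees, a class which contains those with one bad vertex, and Dai--Stoffregen treated their connected sums with either orientation \cite{DS}.
For an arbitrary definite unimodular tree, Ue recently showed that $Y(T)$ has infinite order if $\mub<0$ or $\mub\ge n$ \cite[Theorem 4]{Ue}.
The argument for almost rational trees goes through the identity $\dl=-2\mub$, which fails in general (Example~\ref{ex:two}).
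We do not prove that two cobordant manifolds $Y(T)$ and $Y(T')$ always have the same $\mub$, and we make no assertion about indefinite trees.

Theorem~\ref{thm:top} also constrains symplectic homology balls.
For a subforest $F\subset T$ induced by a set of vertices, let $X(F)\subset X(T)$ be the union of the 0-handle and the corresponding 2-handles, and let $Y(F)=\partial X(F)$.
Contact structures are positive, and symplectic fillings are strong.

\begin{thm}\label{thm:stein}
Let $T$ be a definite tree, and let $\xi$ be a contact structure on $Y(T)$ with a symplectic filling.
Suppose that the filling is a rational homology ball or that $Y(T)$ is an L-space.
Then there is a possibly empty subforest $F$ with $Y(F)=S^3$ such that $X(T)$, with $X(F)$ replaced by a 4-ball, admits a Stein structure filling $\xi$.
If $T$ has no vertex of weight one, then $F$ is empty.
\end{thm}

\noindent
Links of rational singularities are L-spaces \cite{Nem05}.
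So every fillable contact structure on such a link is filled by a Stein structure on the smooth manifold underlying the minimal resolution.
For star-shaped definite trees, the fillable structures were classified by Cavallo and Matkovi\v{c} \cite{CM}.
Mark and Tosun proved the next statement for Seifert fibered homology spheres \cite{MT}.

\begin{thm}\label{thm:convex}
Let $T$ be a definite tree such that $Y(T)$ is an integer homology sphere other than $S^3$.
Then $Y(T)$ is not the oriented boundary of a compact domain in $(\bR^4,\omega_{\mathrm{std}})$ with convex boundary of contact type.
\end{thm}

The following examples mark the limits of Theorems~\ref{thm:main} and~\ref{thm:top}.

\begin{example}
The spin hypothesis is needed.
The star with central weight $1$ and leaves of weights $2,3,7$ presents $\Sigma(2,3,7)$.
Its Wu set consists of the leaves, so $\mub=1$.
Nevertheless, $\Sigma(2,3,7)$ bounds a rational homology ball \cite{FS}.
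\end{example}

\begin{example}\label{ex:two}
Both inequalities in Theorem~\ref{thm:top}(2) can be strict.
The tree in Figure~\ref{fig:two} presents $I_7$.
In an orthonormal basis $e_0;e_1,e_2,e_3;f_1,f_2,f_3$, its vertices are $e_3$, $e_2-e_3$, $e_1-e_2-e_3$, the analogous three vectors in the $f_i$, and $c=(1;-2,-1,-1;-2,-1,-1)$.
Its Wu set consists of $c$ and the leaves, so $d=0$ and $\mub=2$.
The Donaldson and Rokhlin obstructions vanish, while Theorem~\ref{thm:top} gives $\dl\le-2$.

The graph $G(\fs)$ has two components, distinguished by the sign of the $e_0$-coordinate.
Let $x_\pm$ be their classes.
The covectors $(1;-3,-1,-1;-1,-1,-1)$ and $(-1;1,1,1;3,1,1)$ differ by $2c$.
They are joined to the two components, through covectors of norm at most $15$, by the sequence
\[
(-3,-1,-1),\ (-3,-1,1),\ (-3,1,-1),\ (-3,1,1),\ (-1,-1,-1)
\]
and its negative.
Relation (F2) below gives $Ux_+=Ux_-$.
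Hence $\dl=-2$, whereas $-2\mub=-4$.
\end{example}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[dot/.style={circle,fill=black,inner sep=1.8pt}]
\node[dot,label=above:$13$] (c) at (0,0) {};
\node[dot,label=above:$1$] (a) at (-1.5,0) {};
\node[dot,label=above:$1$] (b) at (1.5,0) {};
\node[dot,label=left:$2$] (a1) at (-2.8,0.6) {};
\node[dot,label=left:$3$] (a2) at (-2.8,-0.6) {};
\node[dot,label=right:$2$] (b1) at (2.8,0.6) {};
\node[dot,label=right:$3$] (b2) at (2.8,-0.6) {};
\draw (a1)--(a)--(c)--(b)--(b1);
\draw (a2)--(a);
\draw (b2)--(b);
\end{tikzpicture}
\caption{A definite tree with $d=0$, $\dl=-2$, and $\mub=2$.}
\label{fig:two}
\end{figure}

\subsection*{Methodology.}
The main new ingredient is Lemma~\ref{lem:vanishing}, a vanishing theorem for N\'emethi's lattice homology \cite{Nem08}.
Its proof filters a cube complex by descending links, as in \cite{BB}, and then inducts on a leaf, in a way that resembles the treatment of chordal graphs in \cite{KL}.
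Lattice homology is isomorphic to $HF^-$ by a theorem of Zemke \cite{Zem}, but we also need to know the action of conjugation.
The vanishing theorem lets us recover this action in the one grading that matters, by the argument that Dai and Manolescu used for almost rational trees.
The second ingredient is Lemma~\ref{lem:twisting}.
It adapts to trees the analysis of maximal twisting numbers on Seifert fibered spaces found in \cite{Mas,MT}.
This paper was written by an AI system, and it relies on no computer calculations.

\section{Preparation}

Throughout, $T$ is definite and $Y=Y(T)$.
For $A\subset V$, write $[A]=\sum_{v\in A}v\in L$.
Fix a coset $\fs$ of characteristic covectors, and abbreviate $\delta(\fs)$ to $\delta$.
The {\em height} of $\chi\in\fs$ is
\[
h(\chi)=\frac18\Big(|\chi|^2-\min_{\eta\in\fs}|\eta|^2\Big).
\]
For $v\in V$ we have
\begin{equation}\label{eq:step}
h(\chi-2v)-h(\chi)=\tfrac12\big(|v|^2-\chi\cdot v\big)\in\bZ ,
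\end{equation}
so $h$ takes nonnegative integer values.

For $\chi\in\fs$ and $A\subset V$, let $Q(\chi,A)\subset L\otimes\bR$ be the cube of dimension $|A|$ with corners $\chi-2[B]$, $B\subset A$.
We call $\chi$ its {\em top corner}.
These cubes give a cell decomposition of $L\otimes\bR$.
For $j\ge0$, let $S_j$ be the union of the cubes all of whose corners have height at most $j$.
It is a finite complex, and $G(\fs)$ is the 1-skeleton of $S_0$.

Conjugation of spin$^c$ structures is the map $\chi\mapsto-\chi$.
Thus $\fs$ is spin exactly when $\fs\subset L$.
In that case $\fs$ contains a unique element of the form $w=[W]$, and $W$ is its Wu set.

\begin{lem}\label{lem:wu}
Suppose that $\fs$ is spin.
Then $Q(w,W)$ is the only cube preserved by $-1$, and each of its corners has height $\mub(Y,\fs)+\delta/2$.
\end{lem}

\begin{proof}
The cube $Q(\chi,A)$ is preserved exactly when its center $\chi-[A]$ is zero, which means that $A=W$ and $\chi=w$.
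For $v\in W$, the congruence $w\cdot v\equiv|v|^2$ says that $v$ has an even number of neighbors in $W$.
A forest with an edge has a vertex of degree one, so no two vertices of $W$ are adjacent.
Hence the corners $\sum_{v\in W}\pm v$ all have norm $|w|^2=n+8\mub$.
The minimal norm in $\fs$ is $n-4\delta$.
\end{proof}

Next we record what we need from Floer theory.
Write $\Phi_{Z,\ft}$ for the map on $HF^-$ induced by a spin$^c$ cobordism $(Z,\ft)$.
For a spin$^c$ rational homology sphere, $HF^-$ modulo $U$-torsion is a copy of $\bF[U]$, and $d$ is the grading of its generator.
The torsion in grading $i$ is dual to the torsion in grading $1-i$ for the opposite orientation.
The classes $x_\chi$ have the following properties.

\begin{itemize}
\item[(F1)] The class $x_\chi$ is not $U$-torsion, and its grading is $(n-|\chi|^2)/4=\delta-2h(\chi)$ \cite[\S 9]{OSabs}.
\item[(F2)] If $\eta=\chi\pm2v$ with $v\in V$ and $h(\eta)\ge h(\chi)$, then $x_\eta=U^{h(\eta)-h(\chi)}x_\chi$ \cite[\S 2]{OSplumb}.
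\item[(F3)] If $\fs$ is spin, then the conjugation involution $\iota$ of $HF^-(Y,\fs)$ satisfies $\iota x_\chi=x_{-\chi}$ \cite[Theorem 3.6]{OStri}; compare \cite[\S 3]{DM}.
\end{itemize}

For a spin rational homology sphere, $\dl$ is the largest grading of a homogeneous nontorsion class fixed by $\iota$, and $\du(Y,\fs)=-\dl(-Y,\fs)$.
All three of $\dl\le d\le\du$ vanish on the boundary of a spin rational homology ball.
The invariant $d$ is additive under connected sum and changes sign under orientation reversal, and
\begin{equation}\label{eq:sum}
\dl(Y_1\# Y_2)\le\dl(Y_1)+\du(Y_2),\qquad \du(Y_1\# Y_2)\le\du(Y_1)+\du(Y_2).
\end{equation}
See \cite[\S 5]{HM} and \cite[Proposition 1.3 and Lemma 2.12]{HMZ}.

The complexes $S_j$ are tied to Floer homology by the link surgery formula.

\begin{thm}[Manolescu--Ozsv\'ath, Ozsv\'ath--Stipsicz--Szab\'o]\label{thm:ss}
There is a graded chain complex $\mathcal C$ with homology $HF^-(Y,\fs)$ and a filtration by graded subcomplexes $\mathcal C_0\subset\dots\subset\mathcal C_n=\mathcal C$ with the following properties.
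\begin{enumerate}
\item The $E^2$ page of its spectral sequence is $\bigoplus_{q,j\ge0}H_q(S_j;\bF)$, where $H_q(S_j;\bF)$ has filtration degree $q$ and grading $\delta-2j+q$.
\item The image of $H_*(\mathcal C_0)\to H_*(\mathcal C)$ is the $\bF[U]$-span of the classes $x_\chi$, $\chi\in\fs$.
\end{enumerate}
\end{thm}

\noindent
Here is the translation from the sources.
The complex $\mathcal C$ is the surgery complex of the plumbing link, filtered by the number of components of a sublink.
By \cite[Theorem 1.1]{OSS}, its $E^2$ page is lattice homology, with the absolute grading.
The lattice complex is spanned by the elements $U^iQ$, where $Q$ is a cube.
If the highest corner of $Q$ has height $k$, then $U^iQ$ has grading $\delta-2(i+k)+\dim Q$, and we regard it as the cell $Q$ of $S_{i+k}$.
The lattice differential then becomes the cellular boundary map, which gives (1).
The subcomplex $\mathcal C_0$ consists of one copy of $CF^-(S^3)$ for each spin$^c$ structure on $X(T)$ extending $\fs$.
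The inclusion of that copy induces the corresponding cobordism map, by \cite[Theorem 14.3]{MO} applied to the empty sublink, which gives (2).
Both sources complete with respect to $U$.
As $T$ is definite, this does not affect any single grading.

\section{Proof of the main theorem}

We first bound the homology of the complexes $S_j$.
The rest of the section draws the consequences, ending with Theorems~\ref{thm:top} and~\ref{thm:main}.

\begin{lem}\label{lem:vanishing}
If $q>j$, then $H_q(S_j;\bF)=0$.
\end{lem}

\begin{proof}
Fix $j$.
For $\chi\in\fs$, call a subset $A\subset V$ {\em admissible at $\chi$} if $Q(\chi,A)\subset S_j$, that is, if $h(\chi-2[B])\le j$ for all $B\subset A$.
For $R\subset V$, let $D(\chi,R)$ be the chain complex over $\bF$ with a generator in degree $|A|$ for each $A\subset R$ that is admissible at $\chi$, and with differential
\[
\partial A=\sum_{v\in A}\,(A\setminus\{v\}).
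\]
It is the zero complex when $h(\chi)>j$.

\begin{claim*}
For all $\chi\in\fs$ and $R\subset V$,
\begin{equation}\label{eq:claim}
H_q(D(\chi,R))=0\quad\text{whenever}\quad q>j-h(\chi).
\end{equation}
\end{claim*}

To see that this implies the lemma, list the vertices of $S_j$ as $\chi_1,\chi_2,\dots$ so that the sum of the coordinates in the basis $V$ is nondecreasing.
Since
\[
\partial Q(\chi,A)=\sum_{v\in A}\Big(Q(\chi,A\setminus\{v\})+Q(\chi-2v,A\setminus\{v\})\Big),
\]
the cubes of $S_j$ with top corner among $\chi_1,\dots,\chi_i$ form a subcomplex.
This filters the cellular chain complex of $S_j$ with successive quotients $D(\chi_i,V)$.
As $h(\chi_i)\ge0$, none of them has homology above degree $j$.

We prove the claim by induction on $|R|$, for all $\chi$ at once.
We may assume that $h(\chi)\le j$.
If $R$ is empty, then $D(\chi,R)$ is supported in degree $0$, and \eqref{eq:claim} holds.
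Otherwise, since $T$ is a tree, there is a vertex $v\in R$ with at most one neighbor in $R$.
Put $R'=R\setminus\{v\}$ and $a=h(\chi-2v)-h(\chi)\in\bZ$.
For every $B\subset R'$, equation \eqref{eq:step} gives
\begin{equation}\label{eq:leaf}
h(\chi-2[B]-2v)-h(\chi-2[B])=a+[B]\cdot v\in\{a-1,a\}.
\end{equation}

Suppose that $a\le0$.
Then \eqref{eq:leaf} is never positive, so a set $A\subset R'$ is admissible at $\chi$ if and only if $A\cup\{v\}$ is.
Thus $D(\chi,R)$ is the mapping cone of the identity map of $D(\chi,R')$, and it is acyclic.

Suppose instead that $a\ge1$.
Then \eqref{eq:leaf} is never negative, so for $A\subset R'$ the set $A\cup\{v\}$ is admissible at $\chi$ if and only if $A$ is admissible at $\chi-2v$.
Hence the quotient of $D(\chi,R)$ by $D(\chi,R')$ is $D(\chi-2v,R')$ with degrees raised by one.
We obtain an exact sequence
\[
H_q(D(\chi,R'))\longrightarrow H_q(D(\chi,R))\longrightarrow H_{q-1}(D(\chi-2v,R')).
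\]
If $q>j-h(\chi)$, then $q-1>j-h(\chi)-a=j-h(\chi-2v)$.
Both outer groups vanish by induction, and so does the middle one.
\end{proof}

\noindent
The lemma fails for graph lattices.
Take a 4-cycle with all weights $4$ and the coset of $[V]$.
Then $S_1$ is the union of the faces of a 4-cube that avoid two opposite corners, and this is a 2-sphere.

\begin{lem}\label{lem:component}
Suppose that $\fs$ is spin.
Then $-1$ preserves some component of $G(\fs)$ if and only if $\delta=-2\mub(Y,\fs)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:wu}, the equality $\delta=-2\mub$ holds exactly when $Q(w,W)\subset S_0$.
In that case the component containing $w$ is preserved.
Conversely, suppose that a component $C$ of $S_0$ is preserved.
By Lemma~\ref{lem:vanishing}, it has the mod 2 homology of a point.
Its Euler characteristic is therefore one, so it has an odd number of cells.
The involution $-1$ must preserve one of them, and this cell is $Q(w,W)$.
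\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Consider the spectral sequence of Theorem~\ref{thm:ss}.
By Lemma~\ref{lem:vanishing}, a nonzero summand $H_q(S_j;\bF)$ of the $E^2$ page has grading
\[
\delta-2j+q\le\delta-j.
\]
So the $E^2$ page vanishes in gradings above $\delta$, and the same is true of $HF^-(Y,\fs)$.
In grading $\delta$ the page consists of $H_0(S_0;\bF)$ alone.
No later differential enters this group, because its source would have grading $\delta+1$.
None leaves it, because it has filtration degree $0$.

It follows that the dimension of $HF^-_\delta(Y,\fs)$ is the number of components of $G(\fs)$, and that all of $HF^-_\delta(Y,\fs)$ comes from $H_*(\mathcal C_0)$.
By Theorem~\ref{thm:ss}(2) and (F1), it is spanned by the classes $x_\chi$ with $h(\chi)=0$.
By (F2), such a class depends only on the component $C$ of $G(\fs)$ that contains $\chi$; call it $x_C$.
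The classes $x_C$ span, and their number equals the dimension, so they form a basis.
This proves (1).
Together with (F1), it gives $d=\delta$.

Now let $\fs$ be spin.
Since $HF^-(Y,\fs)$ vanishes in grading $\delta+1$, there is no torsion in $HF^-(-Y,\fs)$ in grading $-\delta=d(-Y,\fs)$.
That graded piece has a single nonzero element, which is nontorsion and must be fixed by $\iota$.
Hence $\dl(-Y,\fs)=-\delta$, and $\du(Y,\fs)=\delta$.

All corners of $Q(w,W)$ have the same height, so (F2) gives $x_w=x_{-w}$.
By (F1) and (F3), this is a nontorsion class of grading $-2\mub$ fixed by $\iota$.
Hence $\dl\ge-2\mub$.

Finally, $HF^-_\delta(Y,\fs)$ modulo torsion is $\bF$, and every $x_C$ maps to its generator.
So for a set $\mathcal I$ of components, the class $\sum_{C\in\mathcal I}x_C$ is nontorsion exactly when $|\mathcal I|$ is odd.
By (F3) and linear independence, it is fixed by $\iota$ exactly when $\mathcal I=-\mathcal I$.
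A set $\mathcal I$ with both properties exists if and only if $-1$ preserves a component.
By Lemma~\ref{lem:component}, we conclude that $\dl=d$ if and only if $d=-2\mub$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $Y_i$ for $(Y(T_i),\fs_i)$.
The connected sum bounds a spin rational homology ball, so $\sum_i d(Y_i)=0$ and $\dl(\#_iY_i)=0$.
For each $i$, the inequalities \eqref{eq:sum} and the equality $\du=d$ of Theorem~\ref{thm:top} give
\[
0\le\dl(Y_i)+\sum_{l\ne i}\du(Y_l)=\dl(Y_i)-d(Y_i)\le0 .
\]
Thus $\dl(Y_i)=d(Y_i)$, and Theorem~\ref{thm:top} yields $d(Y_i)=-2\mub(Y_i)$.
Summing over $i$ completes the proof.
\end{proof}

\section{Proof of the symplectic theorems}

The manifold $Y(T)$ is a union of circle bundles $P_u$, $u\in V$, over spheres with $\deg(u)$ holes, together with a thickened torus for each edge.
The oriented fiber $\phi_u$ of $P_u$ is a meridian of the unknot $u$ in the plumbing link, and the fibration gives it the 0-framing.
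For an edge $uv$, the fibers $\phi_u$ and $\phi_v$ form a basis for the first homology of the corresponding torus.
The curve $\phi_v$ projects to a boundary circle of the base of $P_u$, traversed against the boundary orientation.
In $H_1(P_u;\bZ)$ we have
\begin{equation}\label{eq:relation}
\sum_{v\sim u}\phi_v=\wt(u)\,\phi_u ,
\end{equation}
where the sum is over the neighbors of $u$, and $\phi_u$ has infinite order there if $\deg(u)>0$.

The {\em twisting} of a Legendrian fiber is its contact framing minus the fibration framing.
We use the basic results of convex surface theory as presented in \cite[\S 3]{Hon}.

\begin{lem}\label{lem:twisting}
Let $\xi$ be a tight contact structure on $Y(T)\ne S^3$.
After an isotopy of $\xi$, some fiber $\phi_v$ is Legendrian with twisting $-1$.
\end{lem}

\begin{proof}
If $T$ has one vertex, then $\xi$ is Legendrian surgery on an unknot, by the classification of tight structures on lens spaces \cite{Hon}.
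A standard Legendrian meridian of that unknot has twisting $-1$.
So assume that $T$ has an edge.

Stabilization lowers twisting by one, so it suffices to find a fiber with twisting at least $-1$.
Suppose that there is none.
Among all isotopies of $\xi$ that make one fiber $K_u\subset P_u$ Legendrian for every $u$, choose one that maximizes the total twisting.
Write the twisting of $K_u$ as $-t_u$, so that $t_u\ge2$.
Maximality has the following consequence.
\begin{itemize}
\item[$(*)$] Let $\Sigma$ be a convex surface which is isotopic, in the complement of the $K_v$ with $v\ne u$, to a vertical annulus or torus in $P_u$.
Then a simple closed curve on $\Sigma$ that corresponds to the fiber $\phi_u$ meets the dividing set at least $2t_u$ times.
\end{itemize}
Otherwise we could arrange that it meets the dividing set $2t$ times with $0<t<t_u$, Legendrian realize it with twisting $-t$, and use it in place of $K_u$.

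\smallskip
{\em The pieces.}
Let $N_u$ be a standard neighborhood of $K_u$ whose boundary is ruled by fibers.
Choose $\deg(u)-1$ disjoint vertical annuli in $P_u\setminus \operatorname{int} N_u$, with boundaries on ruling curves, each of which encircles a different hole of the base.
Make them convex.
Each boundary circle of such an annulus meets its dividing set $2t_u$ times, so by $(*)$ the dividing set consists of $2t_u$ arcs running from one side to the other.
Let $M_u$ be the union of $N_u$ with thickenings of these annuli, with the edges rounded.
Then $M_u$ is isotopic to $P_u$, and up to isotopy the dividing set $\Gamma$ of $\partial M_u$ is transverse to the fibers.
Orient $\Gamma$ so that it projects against the boundary orientation of the base.
On the boundary torus that faces the neighbor $v$, it represents a class
\[
2\,(t_u\phi_v-m_{uv}\phi_u),\qquad m_{uv}\in\bZ .
\]
We claim that
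\begin{equation}\label{eq:euler}
\wt(u)\,t_u-\sum_{v\sim u}m_{uv}=2-\deg(u).
\end{equation}

Trivialize $M_u$, with fiber coordinate $\theta\in\bR/\bZ$.
By \eqref{eq:relation}, the left side of \eqref{eq:euler} is $\frac12\int_\Gamma d\theta$.
For $N_u$ alone, $\Gamma$ consists of two contact longitudes and the integral is $2$; the sign is positive because the twisting is negative.
Attaching a thickened annulus inserts two parallel copies of its dividing set with opposite orientations, and their contributions cancel.
It also creates four edges.
At each edge, rounding shifts each of the $2t_u$ strands by $-1/(4t_u)$ in the $\theta$ direction \cite[Lemma 3.11]{Hon}.
Thus each annulus lowers the integral by $2$, which proves \eqref{eq:euler}.
(The sign of the shift is universal.
It can be checked on $\ker(\cos(2\pi t\theta)\,dx-\sin(2\pi t\theta)\,dy)$ over a planar domain, where the integral is twice the Euler characteristic of the domain.)

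\smallskip
{\em The edges.}
Next we claim that
\begin{equation}\label{eq:edge}
|m_{uv}|\le t_v\quad\text{whenever }u\sim v .
\end{equation}
Suppose that $m=m_{uv}$ has $|m|>t_v$.
Between $M_u$ and $M_v$ lies a thickened torus with boundary components $\Sigma_u$ and $\Sigma_v$.
Rule both by curves of class $\phi_v$.
These rulings meet the dividing sets $2|m|$ and $2t_v$ times, respectively.
By the imbalance principle \cite[Proposition 3.17]{Hon}, a convex annulus joining two of them contains a bypass along $\Sigma_u$.
Attaching it gives a parallel convex torus $\Sigma'$, whose dividing set is described by \cite[Lemma 3.15]{Hon}.

If $\Sigma_u$ has more than two dividing curves, then $\Sigma'$ has fewer of the same slope, contrary to $(*)$.
If $\Sigma_u$ has two, then so does $\Sigma'$, and their slope is the Farey neighbor of the old slope that lies closest to $\phi_v$ on one side.
So their class $t'\phi_v-m'\phi_u$ satisfies $|m'|<|m|$ and $|t_um'-t'm|=1$.
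Since $t_u\ge2$, we obtain
\[
|t'|\le\frac{t_u(|m|-1)+1}{|m|}<t_u .
\]
A curve of class $\phi_u$ on $\Sigma'$ need only meet the dividing set $2|t'|$ times, which again contradicts $(*)$.
This proves \eqref{eq:edge}.

\smallskip
{\em The lattice.}
Let $z=\sum_v(t_v-1)v\in L$, and define $\kappa\in L^*$ by $\kappa\cdot u=2-\wt(u)$ for $u\in V$.
By \eqref{eq:euler} and \eqref{eq:edge},
\[
z\cdot u=\wt(u)\,t_u-\sum_{v\sim u}t_v-\wt(u)+\deg(u)\le\kappa\cdot u
\]
for every $u$.
So $\kappa-z$ is a nonnegative combination of the dual vectors $u^*$.
These have positive coordinates in the basis $V$ \cite[Lemma 2.1]{GIM}.
Hence each coordinate $\kappa_v$ is at least $t_v-1>0$.

Realize $X(T)$ as a resolution of a normal surface germ.
By adjunction, the $\kappa_v$ are the discrepancies of the exceptional curves.
A curve on the minimal resolution has discrepancy at most zero.
Therefore the minimal resolution has no exceptional curves, the germ is smooth, and $Y(T)=S^3$.
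This is a contradiction.
\end{proof}

\begin{lem}\label{lem:handle}
Let $F\subset T$ be a subforest, and let $\xi$ be a tight contact structure on $Y(F)\ne S^3$.
Then there are a vertex $v$ of $F$ and a contact structure $\xi'$ on $Y(F-v)$ such that the 2-handle of $v$ is the cobordism of a Legendrian surgery from $\xi'$ to $\xi$.
\end{lem}

\begin{proof}
The manifold $Y(F)$ is the connected sum of the manifolds presented by the components of $F$, and $\xi$ is a connected sum of tight structures on them \cite[\S 4.15]{Gei}.
Apply Lemma~\ref{lem:twisting} to a summand other than $S^3$ to get a Legendrian fiber $\phi_v$ with twisting $-1$.
Contact $(+1)$-surgery on it is smooth surgery on a 0-framed meridian of $v$.
This removes the 2-handle of $v$ and yields a contact structure $\xi'$ on $Y(F-v)$.
Legendrian surgery on the dual knot restores both the handle and $\xi$ \cite[Proposition 6.4.5]{Gei}.
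\end{proof}

By duality, the contact invariant $c^+(\xi)\in HF^+(-Y)$ of a contact rational homology sphere is a linear functional $c_\xi$ on $HF^-(Y)$.
It is supported in the spin$^c$ structure $\fs_\xi$ of $\xi$ and in a single grading, and $c_\xi\circ U=0$.
We use three further properties.
\begin{itemize}
\item[(C1)] If $\xi$ is overtwisted, then $c_\xi=0$.
If $\xi$ has a symplectic filling, then $c_\xi\ne0$.
If the filling is a rational homology ball, then $c_\xi$ is supported in grading $0=d(Y,\fs_\xi)$.
See \cite{OScon} and \cite[Theorem 2.13]{Ghi}.
\item[(C2)] If $Z$ is the cobordism of a Legendrian surgery from $\xi'$ to $\xi$, then $c_\xi\circ\Phi_{Z,\ft}$ equals $c_{\xi'}$ for the canonical spin$^c$ structure $\ft$ and is zero for every other one \cite[Lemma 2.11]{Ghi}.
\item[(C3)] If an integer homology sphere $(Y,\xi)$ is the convex boundary of a domain in $(\bR^4,\omega_{\mathrm{std}})$, then $c^+(\xi)$ lies in the image of $HF^\infty(-Y)$ \cite{MT}.
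Equivalently, $c_\xi$ vanishes on $U$-torsion.
\end{itemize}
For a subforest $F$, let $x_\chi^F\in HF^-(Y(F))$ be the class defined by the restriction of the spin$^c$ structure $\chi$ to $X(F)$.
Let $Z$ be the cobordism given by the 2-handle of a vertex $v$ of $F$.
Since $Y(F-v)$ is a rational homology sphere, the composition law reads
\begin{equation}\label{eq:compose}
x_\chi^F=\Phi_{Z,\chi|_Z}\big(x_\chi^{F-v}\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
The functional $c_\xi$ is nonzero and is supported in grading $d(Y,\fs_\xi)$.
For a rational homology ball this is (C1), and for an L-space it follows from (C1) and $c_\xi\circ U=0$.
By Theorem~\ref{thm:top}, there is a covector $\chi$ with $c_\xi(x_\chi)\ne0$.

Starting with $F=T$ and $\xi_F=\xi$, suppose that $\xi_F$ is a contact structure on $Y(F)$ whose invariant is nonzero on $x_\chi^F$.
Then $\xi_F$ is tight.
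If $Y(F)\ne S^3$, then Lemma~\ref{lem:handle} presents it as Legendrian surgery on a contact structure $\xi_{F-v}$.
By \eqref{eq:compose} and (C2), the invariant of $\xi_{F-v}$ is nonzero on $x_\chi^{F-v}$.
We may therefore continue until $Y(F)=S^3$, at which point $\xi_F$ is the standard tight structure.
Attaching the removed handles to the standard 4-ball, in the reverse order, gives the required Stein filling.

Each component of the final $F$ presents $S^3$.
Its lattice is standard by \cite{Don}, so it has a vertex of weight one by \cite{GIM}.
Hence $F$ is empty if $T$ has no such vertex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Suppose that such a domain exists, and let $\xi$ be the contact structure on its boundary.
The domain is a homology ball, so $L\cong I_n$, and the shortest characteristic covectors are the elements of $\{\pm1\}^n$.
Their classes $x_\chi$ are nontorsion and have grading $0$.
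By (C1) and (C3), we have $c_\xi(x_\chi)\ne0$ for all of them.

Apply Lemma~\ref{lem:handle} with $F=T$ to obtain a vertex $v$ and a Legendrian surgery cobordism $Z$.
By \eqref{eq:compose} and (C2), every $\chi\in\{\pm1\}^n$ restricts to the canonical spin$^c$ structure on $Z$.
The second rational homology of $Z$ is spanned by $v^*$, so $\chi\cdot v^*$ takes the same value for all $\chi\in\{\pm1\}^n$.
This is impossible, because $v^*\ne0$.
\end{proof}

\begin{thebibliography}{HMZ18}

\bibitem[BB97]{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997).

\bibitem[CM26]{CM} A.~Cavallo and I.~Matkovi\v{c}, \emph{Fillable structures on negative-definite Seifert fibred spaces}, arXiv:2604.28174.

\bibitem[Dai18]{Dai} I.~Dai, \emph{On the Pin(2)-equivariant monopole Floer homology of plumbed 3-manifolds}, Michigan Math. J. \textbf{67} (2018).

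\bibitem[DM19]{DM} I.~Dai and C.~Manolescu, \emph{Involutive Heegaard Floer homology and plumbed three-manifolds}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem[DS19]{DS} I.~Dai and M.~Stoffregen, \emph{On homology cobordism and local equivalence between plumbed manifolds}, Geom. Topol. \textbf{23} (2019).

\bibitem[Don87]{Don} S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987).

\bibitem[Elk95]{Elk} N.~D. Elkies, \emph{A characterization of the $\bZ^n$ lattice}, Math. Res. Lett. \textbf{2} (1995).

\bibitem[FS84]{FS} R.~Fintushel and R.~J. Stern, \emph{A $\mu$-invariant one homology 3-sphere that bounds an orientable rational ball}, Contemp. Math. \textbf{35} (1984).

\bibitem[Gei08]{Gei} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem[Ghi06]{Ghi} P.~Ghiggini, \emph{Ozsv\'ath--Szab\'o invariants and fillability of contact structures}, Math. Z. \textbf{253} (2006).

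\bibitem[GIM26]{GIM} J.~E. Greene, A.~Issa, and D.~McCoy, \emph{Tree lattices and the Neumann--Zagier conjecture}, arXiv preprint, October 2026.

\bibitem[HM17]{HM} K.~Hendricks and C.~Manolescu, \emph{Involutive Heegaard Floer homology}, Duke Math. J. \textbf{166} (2017).

\bibitem[HMZ18]{HMZ} K.~Hendricks, C.~Manolescu, and I.~Zemke, \emph{A connected sum formula for involutive Heegaard Floer homology}, Selecta Math. \textbf{24} (2018).

\bibitem[Hon00]{Hon} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. \textbf{4} (2000).

\bibitem[Kha26]{Kha} I.~Khan, \emph{The Heegaard Floer $d$-invariant for more rational homology spheres}, arXiv:2605.05332.

\bibitem[KL22]{KL} M.~Kim and A.~Lew, \emph{Complexes of graphs with bounded independence number}, Israel J. Math. \textbf{249} (2022).

\bibitem[MO25]{MO} C.~Manolescu and P.~Ozsv\'ath, \emph{Heegaard Floer homology and integer surgeries on links}, Geom. Topol. \textbf{29} (2025).

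\bibitem[MT22]{MT} T.~E. Mark and B.~Tosun, \emph{On contact type hypersurfaces in 4-space}, Invent. Math. \textbf{228} (2022).

\bibitem[Mas08]{Mas} P.~Massot, \emph{Geodesible contact structures on 3-manifolds}, Geom. Topol. \textbf{12} (2008).

\bibitem[N\'em05]{Nem05} A.~N\'emethi, \emph{On the Ozsv\'ath--Szab\'o invariant of negative definite plumbed 3-manifolds}, Geom. Topol. \textbf{9} (2005).

\bibitem[N\'em08]{Nem08} A.~N\'emethi, \emph{Lattice cohomology of normal surface singularities}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008).

\bibitem[Neu80]{Neu} W.~D. Neumann, \emph{An invariant of plumbed homology spheres}, Topology Symposium Siegen 1979, Lecture Notes in Math. 788, Springer, 1980.

\bibitem[OSS14]{OSS} P.~Ozsv\'ath, A.~I. Stipsicz, and Z.~Szab\'o, \emph{A spectral sequence on lattice homology}, Quantum Topol. \textbf{5} (2014).

\bibitem[OS03a]{OSabs} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003).

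\bibitem[OS03b]{OSplumb} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On the Floer homology of plumbed three-manifolds}, Geom. Topol. \textbf{7} (2003).

\bibitem[OS05]{OScon} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Heegaard Floer homology and contact structures}, Duke Math. J. \textbf{129} (2005).

\bibitem[OS06]{OStri} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. \textbf{202} (2006).

\bibitem[Sav02]{Sav} N.~Saveliev, \emph{Fukumoto--Furuta invariants of plumbed homology 3-spheres}, Pacific J. Math. \textbf{205} (2002).

\bibitem[Sie80]{Sie} L.~Siebenmann, \emph{On vanishing of the Rohlin invariant and nonfinitely amphicheiral homology 3-spheres}, Topology Symposium Siegen 1979, Lecture Notes in Math. 788, Springer, 1980.

\bibitem[Sti08]{Sti} A.~I. Stipsicz, \emph{On the $\mub$-invariant of rational surface singularities}, Proc. Amer. Math. Soc. \textbf{136} (2008).

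\bibitem[Ue26]{Ue} M.~Ue, \emph{10/8-inequality for a spin 4-orbifold with boundary and its application}, arXiv:2611.31778.

\bibitem[Zem25]{Zem} I.~Zemke, \emph{The equivalence of lattice and Heegaard Floer homology}, Duke Math. J. \textbf{174} (2025).

\end{thebibliography}

\end{document}
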